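\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Torsion and volume]{An almost linear volume bound for the torsion in the cohomology of projective manifolds}
\author{Claude}
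\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F45, 14F22, 14P10, 32U05}

\begin{abstract}
We prove that the torsion subgroup of the integral cohomology of a canonically polarized manifold of dimension $n$ and volume less than $v$ has order at most $\exp(C_nv\log v)$. Apart from the logarithm, this is optimal in every degree in which torsion can occur. The same bound holds for all complex projective manifolds, with the volume of an adjoint divisor in place of the canonical volume. An estimate of this strength was known only in degree two.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

\subsection{The case of degree two}
Let $X$ be a connected complex projective manifold of dimension $n$, and let $H$ be a very ample divisor on $X$. Counting the singular members of Lefschetz pencils bounds the Betti numbers of $X$, and also the number of generators of the torsion subgroup of $H^*(X,\ZZ)$. It says nothing about the order of that subgroup.

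The first group that can have torsion is $H^2(X,\ZZ)$, whose torsion is that of the N\'eron--Severi group. An explicit bound for it was found by Kweon \cite{Kw} and much improved by Gu.

\begin{theorem}[\cite{Gu}]\label{gu}
Let $n\geq 2$, and let $\gamma\geq 1$ be the genus of a smooth curve cut out by $n-1$ members of $|H|$. Then $\#H^2(X,\ZZ)_{\tors}\leq (768\gamma^5(\gamma+2))^\gamma$.
\end{theorem}

Kweon represents torsion classes by divisors and counts the components of a parameter space. Gu restricts them to the members of a pencil of curves and bounds the torsion sections of the relative Jacobian. Both arguments depend on the fact that a torsion class of degree two comes from a line bundle.

\subsection{The case of higher degree}
No comparable description is available in higher degree. This is already so for $H^3(X,\ZZ)_{\tors}$, which is the Brauer group modulo its divisible part. Kweon and Venkatesh used a cylindrical cell decomposition instead.

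\begin{theorem}[\cite{KV}]\label{kv}
If $X\subset\PP^N$ is defined by equations of degree at most $\delta$, then $\log_2\#H^i(X,\ZZ)_{\tors}\leq \delta^{2^{3N^2}}$ for all $i$.
\end{theorem}

The large exponent is caused by the repeated formation of discriminants. It is observed in \cite[Section 2]{KV} that Morse theory suggests a far smaller bound, but that the differentials of a Morse complex are hard to control because they are not algebraic. Riemannian geometry indicates what to hope for. For closed manifolds of dimension other than three with curvature in $[-1,0)$, the logarithm of the order of the torsion is at most linear in the volume \cite{BGS}. We prove the analogue for projective manifolds, up to a logarithm.

\begin{theorem}\label{mthm}
For every $n$ there is a constant $C_n$ with the following property. Let $X$ be a connected complex projective manifold of dimension $n$, and let $H$ be a very ample divisor such that $H-K_X$ is nef. Put $v=H^n+1$. Then $H_*(X,\ZZ)$ is a direct summand of the homology of a complex of free abelian groups of total rank at most $C_nv$, whose differentials have entries of absolute value at most $v^{C_n}$. Moreover,
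\[
\log\#H^*(X,\ZZ)_{\tors}\leq C_n\,v\log v .
\]
\end{theorem}

\begin{remark}
The hypothesis holds for $H=K_X+(n+2)H_0$ with $H_0$ any very ample divisor. If $K_X$ is ample, it holds for a multiple of $K_X$ depending only on $n$. Section \ref{applications} shows that the bound cannot be lowered below a multiple of $v$, and that for smooth $X$ the exponent $2^{3N^2}$ in Theorem \ref{kv} can be replaced by $N+o(1)$ as $\delta\to\infty$. We do not know whether the factor $\log v$ is needed. We do not compute $C_n$.
\end{remark}

The proof has three parts. First we embed $X$ so that each ball of a fixed radius contains only a bounded amount of $X$ and of the critical loci of a random projection. The manifold is then covered by $O(v)$ such balls. Next we show that, inside a ball, parallel transport of thimbles is given by matrices of bounded size whose entries are polynomial in $v$. This step involves only single critical points and pairs of them, so no discriminant is iterated. Finally we glue the local chain complexes.

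Several ingredients adapt known ideas. Lemma \ref{lech} is a global form of Lech's inequality \cite{Lech} and a weak form of Mumford's linear stability \cite{Mu}. Its proof combines the familiar comparison of ordinary and Frobenius powers with a regularity argument as in \cite{Ke}. Our embedding is a variant of the balanced embeddings of \cite{BLY} and \cite{Zh}. The induction over polydiscs is in the spirit of L\^e's proof of the monodromy theorem \cite{Le}, and Lemma \ref{annuli} is a one-dimensional case of the methods of Binyamini and Novikov \cite{BN}. Gluing along nested covers goes back to Gromov \cite{Gr}, and the last determinant estimate to Gabber (see \cite{So}).

\section{Proof of Theorem \ref{mthm}}

Put $L=(n+2)H$ and $V=H^0(X,L)$, and fix a Hermitian metric on $V$. The letter $C$ denotes varying constants that depend only on $n$. Constants written $C_X$ may depend on $X$, $H$ and this metric, but not on the operator $A$ introduced below. We normalize $dd^c$ so that $dd^c\log\|z\|$ represents the hyperplane class.

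We use the comparison principle \cite{GZ}: if $\theta$ is a K\"ahler form on a compact manifold of dimension $p$, and $\psi_1,\psi_2$ are bounded $\theta$-plurisubharmonic functions, then
\begin{equation}\label{comparison}
\int_{\{\psi_1<\psi_2\}}(\theta+dd^c\psi_2)^p\leq\int_{\{\psi_1<\psi_2\}}(\theta+dd^c\psi_1)^p .
\end{equation}

\subsection{Linear subsystems}
For a subspace $U\subset V$, let $U^{[n]}$ be its moving self-intersection number, with $0^{[n]}=0$.

\begin{lemma}\label{lech}
We have $L^n-U^{[n]}\leq C\codim U$.
\end{lemma}

\begin{proof}
Let $V_1\subset H^0(X,H)$ be base point free of dimension $n+1$. By Kodaira vanishing, $H^i(X,jH)=0$ for $i>0$ and $j\geq2$. The direct image of $\OO_X$ under the finite map defined by $V_1$ is therefore $(n+2)$-regular, and $\Sym^{n+2}V_1\otimes V\to H^0(X,2L)$ is surjective. Hence the image $U'$ of $\Sym^{n+2}V_1\otimes U$ has codimension $c'\leq C\codim U$. Sections in $U'$ lie in the base ideal $\mathfrak b$ of $U$.

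Spread out these data, together with a resolution of $\mathfrak b$, and reduce to a general geometric fiber of characteristic $p>0$. This preserves $c'$, $L^n$, $U^{[n]}$ and the ampleness of $2H-K_X$. Let $F$ be the Frobenius morphism for a large power $q$ of $p$. By duality,
\[
(F_*\OO_X)^\vee\otimes L=F_*\OO_X(K_X+q(L-K_X)).
\]
Since $L-iH-K_X$ is ample for $i\leq n$, Serre vanishing shows that this bundle is $0$-regular, hence globally generated. It has rank $q^n$, so $q^n+n$ sections generate it. Thus $F_*\OO_X\otimes L$ is a subbundle of $\OO_X(2L)^{\oplus(q^n+n)}$.

A section of $qL$ is a section of this subbundle. If all its components lie in $U'$, it lies in $\mathfrak b^{[q]}\subset\mathfrak b^q$. Consequently
\[
h^0(qL)-h^0(\mathfrak b^q\otimes\OO_X(qL))\leq (q^n+n)c'.
\]
The second term on the left is at most $U^{[n]}q^n/n!+o(q^n)$. Letting $q\to\infty$ proves the Lemma.
\end{proof}

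Let $z_0$ denote a local lift to $V^*$ of the embedding given by $V$. For a positive semidefinite operator $A$ on $V^*$, put
\[
z_A=e^{-A}z_0,\qquad u=\log\frac{\|z_A\|}{\|z_0\|}\leq0,\qquad \omega_A=dd^c\log\|z_A\|=\omega_0+dd^cu .
\]

\begin{lemma}\label{energy}
We have $\int_X|u|\,(\omega_0+\omega_A)^n\leq C\tr A+C_X$.
\end{lemma}

\begin{proof}
For $U\subset V$ put $\varphi_U=\log(\|z_0|_U\|/\|z_0\|)$. The mass of $(\omega_0+dd^c\varphi_U)^n$ on $\{\varphi_U>-\tau\}$ is lower semicontinuous in $U$, and increases to $U^{[n]}$ as $\tau\to\infty$. By Lemma \ref{lech} and the compactness of Grassmannians, there is $\tau_0\leq C_X$ for which this mass is at least $L^n-C\codim U$ for all $U$.

Given $\tau\geq4\tau_0$, let $U$ be the annihilator of the eigenvectors of $A$ with eigenvalue greater than $\tau/4$. Then $u\geq\varphi_U-\tau/4$. Put $\varphi=\max(\varphi_U,-k)$ with $k$ large. The set $\{2\varphi+\tau/2<u\}$ contains $\{u<-\tau\}$ and is contained in $\{\varphi_U<-\tau_0\}$. By \eqref{comparison} for the form $2\omega_0$,
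\[
\int_{\{u<-\tau\}}(\omega_0+\omega_A)^n\leq 2^n\int_{\{\varphi_U<-\tau_0\}}(\omega_0+dd^c\varphi)^n\leq C\codim U.
\]
Now integrate over $\tau$.
\end{proof}

\subsection{The choice of an embedding}
Put $\EE=(V^*)^{\otimes 6}$, and embed $X$ in the projective space of lines in $\EE$ by
\[
Z=z_A^{\otimes3}\otimes z_0^{\otimes3}.
\]
For a subspace $\Pi\subset T_xX$, let $\widehat\Pi\subset\EE$ be spanned by $Z(x)$ and its derivatives along $\Pi$. Let $\omega(\Pi)$ be the pull-back of the Pl\"ucker Fubini--Study form under $(x,\Pi)\mapsto\widehat\Pi$. We put $\Omega=\omega(0)+\omega(TX)$, a K\"ahler form in the class $6(n+2)L+K_X$. Note that $\omega(0)=3\omega_A+3\omega_0$.

For $1\leq j\leq n$, a linear map $g:\EE\to\CC^{j+1}$ gives a tuple of sections of $6L$, again denoted $g$. Let $b\subset\lambda$ stand for a line and a hyperplane in $\CC^{j+1}$. We consider three systems of linear conditions on $g$, each depending on a point of a projective manifold $P$. In (b) and (c) we assume $j\geq2$.
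\begin{itemize}
\item[(a)] $P=\{(x,b,\lambda)\}$. The section $g\bmod b$ vanishes at $x$, and so does the derivative of $g\bmod\lambda$.
\item[(b)] $P=\{(x,b,\lambda,\xi,\Pi)\}$, where $\xi\subset\Pi\subset T_xX$ have dimensions $1$ and $n-j+1$. In addition to (a), the derivative of $g\bmod b$ vanishes on $\Pi$, and the Hessian of $g\bmod\lambda$ vanishes on $\xi\times\Pi$.
\item[(c)] $P=\{(x,x',b,\lambda,\lambda')\}$. Condition (a) holds at $(x,b,\lambda)$ and at $(x',b,\lambda')$.
\end{itemize}
They describe critical points of $[g]$, degenerate critical points, and pairs of critical points with the same image. Cubic forms in $z_0$ span the $3$-jets at any point and the pairs of $1$-jets at distinct points. So the number of independent conditions is constant, provided $x\neq x'$ in (c). It equals $\dim P-(j-1)$ in (a), and $\dim P-(j-2)$ in (b) and (c).

The conditions span a subspace of $\EE\otimes(\CC^{j+1})^*$. Let $\zeta_A$ be its Pl\"ucker vector, formed with local frames independent of $A$, and let $\theta_A$ be the corresponding semipositive form. The forms $\omega(\Pi)$ are of the same kind: they belong to the condition that a section and its derivatives along $\Pi$ vanish. In case (c) we write $\tilde u=u(x)+u(x')$.

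\begin{lemma}\label{potentials}
Put $\psi=\log(\|\zeta_A\|/\|\zeta_0\|)$. For {\rm(a)}, {\rm(b)} and the forms $\omega(\Pi)$,
\[
\theta_A=\theta_0+dd^c\psi,\qquad Cu-C_X\leq\psi\leq0,\qquad \theta_A\leq e^{-2\psi}\theta_0 .
\]
In case {\rm(c)}, the coordinates of $\zeta_A$ generate an ideal $\mathfrak a$ that is independent of $A$ and, in local coordinates, depends only on $n$ and $j$. The same formulas hold on a log resolution of $\mathfrak a$, with $\tilde u$ in place of $u$.
\end{lemma}

\begin{proof}
We begin with the ideal. Near a point of the diagonal, the conditions (c) extend $\OO_{X\times X}$-linearly to functions of $(x,x',y)$. They vanish on $I^2I'^2$, where $I$ and $I'$ are the ideals of $y=x$ and $y=x'$. The quotient by $I^2I'^2$ is finite over $\OO_{X\times X}$, and its fiber is the space of $3$-jets. By Nakayama's lemma, any space of functions spanning the $3$-jets yields the same ideal of maximal minors as the space of all holomorphic functions. This applies to the linear forms in $Z$ and to the cubic forms in $z_0$.

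The vector $\zeta_A$ is the image of $\zeta_0$ under a constant linear map of norm at most one. This gives everything except the lower bound for $\psi$. Choose a unit linear form $\ell$ with $|\ell(z_A)|\geq\|z_A\|/2$ at the one or two points in question. Restrict the conditions to the sections $\sigma\phi$, where $\sigma=\ell(z_A)^3$ and $\phi$ is cubic in $z_0$. Multiplication by $\sigma$ acts on the conditions by a triangular matrix of size at most $C$, with diagonal entries $\sigma(x)$ or $\sigma(x')$. The minors formed with the $\phi$ alone have norm at least $\|\zeta_0\|/C_X$, by compactness and, in case (c), by the equality of ideals. The lower bound follows.
\end{proof}

Let $\omega_{\rm fl}$ be the sum of the Fubini--Study forms in the variables $b,\lambda$ and, where present, $\lambda'$. On the space $P$ of (b), put
\[
\rho=\Omega+\omega(\xi)+\omega(\Pi)+\omega_{\rm fl}.
\]
Let $\nu_1$ be the sum of $\Omega^n$ and the direct images on $X$ of the measures $(\theta_A+\rho)^{\dim P}$ in (b), for $2\leq j\leq n$.

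\begin{lemma}\label{onebody}
We have $\int|u|\,d\nu_1\leq C\tr A+C_X$.
\end{lemma}

\begin{proof}
Let $\alpha=\alpha_0+dd^c\psi$ and $\alpha'=\alpha_0'+dd^c\psi'$ be semipositive forms on a $p$-dimensional projective manifold over $X$, with $\alpha_0,\alpha_0'$ semipositive and independent of $A$. Suppose that $\psi$ and $\psi'$ lie between $\kappa u-C_X$ and $0$, and that $[\alpha']-[\alpha]$ is ample. We claim that
\begin{equation}\label{transfer}
\int|u|\,\alpha^p\leq 7\int|u|\,(\alpha'+2\kappa\omega_A)^p+C_X .
\end{equation}
Write $\alpha_0'=\alpha_0+\eta+dd^c\chi$ with $\eta$ K\"ahler. Apply \eqref{comparison} to the form $\alpha_0'+2\kappa\omega_0$ and the functions
\[
\psi_1=\psi'+2\kappa(u+\tau/4),\qquad \psi_2=\psi-\chi .
\]
For $\tau\geq C_X$, the set $\{\psi_1<\psi_2\}$ contains $\{u<-\tau\}$ and lies in $\{u<-\tau/7\}$. Integration over $\tau$ gives \eqref{transfer}.

Taking $\alpha=\Omega$ and $\alpha'=(6n+13)\omega_0$, and using Lemma \ref{energy}, we obtain the required bound for $\int|u|\,\Omega^n$.

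In case (b), the bundle of conditions has a filtration whose graded pieces are tensor constructions in $L$ and the tautological bundles. Hence $[\theta_A]$ is a combination of the classes of the summands of $\rho$, with coefficients depending only on $n$ and $j$. These classes are nef and their sum is ample. So \eqref{transfer} applies to $\alpha=\theta_A+\rho$ and $\alpha'=C\rho$.

It remains to see that the direct image of $\rho^{\dim P}$ is at most $C\Omega^n$. Split the tangent bundle of the flag bundle by the unitary connection on the orthogonal complement of $Z$ in $\widehat{TX}$. In horizontal directions, the derivatives of $\widehat\xi$ and $\widehat\Pi$ are bounded by those of $[Z]$ and $\widehat{TX}$. On the fibers, $\rho$ is a standard invariant metric. This gives the estimate.
\end{proof}

For a measure $\nu$ on $X$, let $M(\nu)=\int z_Az_A^*\|z_A\|^{-2}\,d\nu$, a positive semidefinite operator on $V^*$. Let $d_A(x,x')$ be the angle between the lines $[z_A(x)]$ and $[z_A(x')]$. Evaluating $M(\nu)$ on $z_A(x)$ gives
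\begin{equation}\label{ballmass}
\nu\{x':d_A(x,x')\leq\pi/4\}\leq2\|M(\nu)\| .
\end{equation}
We put $\Lambda=1+\|M(\nu_1)\|$.

Now consider case (c), and put $m=\dim P$. Let $\theta^1,\theta^2$ be the forms of type (a) at the two points. A form of type (a) is at most $C(\Omega+\omega_{\rm fl})$, since its subspace is $Z\otimes b^\perp+\widehat{TX}\otimes\lambda^\perp$. We may thus choose a multiple
\[
\Theta=C\big(\Omega(x)+\Omega(x')+\omega_{\rm fl}\big)\geq2(\theta^1+\theta^2).
\]
Then $\Theta'=\Theta-\theta^1-\theta^2+\theta_A$ is at least $\Theta/2+\theta_A$. Let $\NN\subset P$ be the set where $d_A(x,x')\leq\pi/4$. Fix a continuous cut-off function of $d_A(x,x')$ that is $1$ up to $\pi/8$ and $0$ off $\NN$. Multiply $\Theta'^m$ by it, push forward to the first factor $X$, and sum over $j$. Call the result $\nu_2$.

\begin{lemma}\label{twobody}
We have $\int|u|\,d\nu_2\leq\Lambda\,(C\tr A+C_X)$.
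\end{lemma}

\begin{proof}
We work on a log resolution of $\mathfrak a$. Let $f=f_A\leq0$ be the logarithm of the product of the sines of the principal angles between the two subspaces of type (a). Then $dd^cf=\Theta'-\Theta+[E]$, with $E$ an effective divisor.

For a unit vector $z$, consider the subspace $z^2V^*\subset\Sym^3V^*$. Two such subspaces, for non-proportional $z$ and $z'$, meet only in $0$. Their angle is bounded below in terms of the angle between $z$ and $z'$, as one checks by compactness in dimension four. Since $\widehat{T_xX}\subset z_A^2V^*\otimes(V^*)^{\otimes3}$, there is $\kappa\leq C$ with $f>-\kappa$ off $\NN$.

Let $\tilde f\geq f$ be a fixed smooth convex increasing function of $f$, equal to $f$ for $f\geq-\kappa$ and constant for $f\leq-\kappa-1$. Where $f\geq-\kappa-1$, the principal angles are bounded below, so $f$ has bounded derivatives as a function of the two subspaces. Hence $dd^c\tilde f\leq C\Theta$.

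Put $I_a=\int_\NN|\tilde u|\,\Theta'^a\wedge\Theta^{m-a}$ and $T=\Theta'^{a-1}\wedge\Theta^{m-a}$. Since $dd^c\tilde u\leq\Theta$, Stokes' theorem gives
\[
\int|\tilde u|\,dd^c(f-\tilde f)\wedge T=\int(\tilde f-f)\,dd^c\tilde u\wedge T\leq\int_\NN|f|\,\Theta\wedge T.
\]
The function $f-\tilde f$ is supported in $\NN$, and $[E]$ contributes nonnegatively on the left. Therefore
\begin{equation}\label{recursion}
I_a\leq CI_{a-1}+\int_\NN|f|\,\Theta\wedge T .
\end{equation}

Lemma \ref{potentials} gives $|f|\leq|f_0|+C|\tilde u|+C_X$. Let $\kappa'$ be a large constant. The region $|f_0|\leq\kappa'|\tilde u|$ contributes at most $(C+\kappa')I_{a-1}+C_X$ to the last integral, because the total mass of $\Theta\wedge T$ is independent of $A$. On the remaining region, Lemma \ref{potentials} gives
\[
\Theta\wedge T\leq C_X\,e^{C|f_0|/\kappa'}(\Theta_0+\theta_0)^m ,
\]
where $\Theta_0$ is $\Theta$ for $A=0$. Locally, $\mathfrak a$ has a log resolution depending only on $n$ and $j$. On it, $\Theta_0+\theta_0$ is smooth and $f_0$ has logarithmic poles of order at most $C$. So for some $\kappa'$ depending only on $n$, the remaining region contributes at most $C_X$.

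Thus \eqref{recursion} yields $I_m\leq CI_0+C_X$. By \eqref{ballmass}, $I_0\leq C\Lambda\int|u|\,\Omega^n$, and Lemma \ref{onebody} finishes the proof.
\end{proof}

\begin{proposition}\label{balanced}
There is an $A$ such that every $d_A$-ball of radius $\pi/4$ has mass at most $C$ for $\nu_1+\nu_2$.
\end{proposition}

\begin{proof}
The operator $M_A=M(\nu_1+\nu_2/\Lambda)$ depends continuously on $A$. Let $a_i$ be the eigenvalues of $A$, and let $p_i$ be the squared absolute values of the coordinates of $z_A/\|z_A\|$ in an orthonormal eigenbasis. Then $p_i\leq e^{-2a_i-2u}$, so $\sum p_ia_i\leq|u|+\frac12\log\dim V$. The total masses of $\nu_1$ and $\nu_2$ are at most $C_X$. Lemmas \ref{onebody} and \ref{twobody} therefore give
\[
\tr(M_AA)\leq C\tr A+C_X .
\]
Let $\mathcal K=\{A\geq0:\tr A\leq R\}$. By Brouwer's theorem, the map sending $A$ to the point of $\mathcal K$ nearest to $A+M_A$ has a fixed point. There, $\tr(M_AA')\leq\tr(M_AA)$ for all $A'\in\mathcal K$. Hence $R\|M_A\|\leq CR+C_X$. For $R\geq C_X$ we get $\|M_A\|\leq C$. This bounds first $\Lambda$ and then $\|M(\nu_2)\|$. Now apply \eqref{ballmass}.
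\end{proof}

We fix this $A$. No constant $C_X$ will occur again. Let $d$ be the angular distance on $X$ in the embedding $Z$, and let $B(x,r)$ denote its open balls. Note that $d\geq d_A$. By Lelong's inequality \cite{Ch}, a ball of radius $\epsilon\leq\pi/4$ has $\omega(0)$-volume at least $\epsilon^{2n}/C$. Thus, for $\epsilon\leq\pi/16$, an $\epsilon$-separated subset of $X$ has
\begin{equation}\label{packing}
\begin{gathered}
\text{at most $Cv\epsilon^{-2n}$ points in all, and}\\
\text{at most $C\epsilon^{-2n}$ points in any ball of radius $\pi/16$.}
\end{gathered}
\end{equation}

\subsection{Polydiscs}
Fix $x_0\in X$ and $r>0$. Up to the end of Subsection \ref{transport}, \emph{bounded} means bounded in terms of $n$ and $r$.

Suppose we are given an open set $W\subset X$, open balls $B^j\subset\CC^j$ centered at $0$ for $0\leq j\leq n$, a finite holomorphic map $w=(w_1,\dots,w_n):W\to B^n$, and radii $R_1,\dots,R_n$. For $b\in B^j$ put
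\[
Y_b=\{x\in W:(w_1,\dots,w_j)(x)=b,\ |w_i(x)|\leq R_i\text{ for }i>j\}.
\]
For $j=0$ we simply write $Y$. Let $\Sigma_j$ be the set of $b\in B^j$ such that $dw_1\wedge\dots\wedge dw_j$ vanishes somewhere on $Y_b$. Put $\Delta_n=\Sigma_n$. For $1\leq j<n$, let $\Delta_j$ consist of $\Sigma_j$ and of those $b$ for which $w_{j+1}|_{Y_b}$ has a degenerate critical point or two critical points with the same value.

\begin{proposition}\label{polydisc}
Such data exist with the following properties, where $s$, $1/r'$ and the degree of $w$ are bounded.
\begin{enumerate}
\item $B(x_0,r')\subset Y\subset W\subset B(x_0,r)$.
\item The $w_i$ are quotients of sections of $6L$, and $W$ is a union of connected components of $w^{-1}(B^n)$.
\item For $1\leq j\leq n$ and $b\in B^{j-1}$, the disc $\{b\}\times\{|t|\leq2R_j\}$ lies in $B^j$. It meets $\Delta_j$ in at most $s$ points, all with $|t|<R_j/10$.
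\end{enumerate}
\end{proposition}

\begin{proof}
Let $g_0,\dots,g_n$ be independent standard Gaussian linear forms on $\EE$. Put $B=B(x_0,\pi/16)$. On $B$, normalize $Z$ by $\langle Z(x),Z(x_0)\rangle=1$.

\emph{Volumes.} For each $j$, consider the loci in $P$, with $x,x'\in B$ and $x\neq x'$, where $(g_0,\dots,g_j)$ satisfies (a), (b) or (c). Almost surely they have the expected dimension $e$. By Crofton's formula, the expected current of such a locus is the top Chern form of the bundle of conditions with its quotient metric. The curvature of a quotient of a trivial bundle is bounded by its trace $\theta_A$. So for any K\"ahler form $\alpha$, the expected integral of $\alpha^e$ over the locus is at most $C\int(\theta_A+\alpha)^{\dim P}$, taken over the part of $P$ above $B$.

Take $\alpha=\Omega+\omega_{\rm fl}$, $\rho$ and $\Theta/2$ in the three cases. Let $\Phi(g)$ be the sum of the $e$-dimensional volumes of the images of all these loci under $b$, with $\Phi(g)=\infty$ if one of them has excess dimension. By Proposition \ref{balanced}, $\Phi$ has expectation at most $C$. So does its average $\Phi_j$ over the action of $U(j)$ on $(g_1,\dots,g_j)$. Likewise the expectation of $\int_B[g]^*\omega_{FS}^n$ is $\int_B\omega(0)^n\leq C$.

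\emph{Properness.} By \eqref{packing} and Dudley's entropy bound \cite{Du}, with probability at least $0.99$ we have
\[
\|g(x)-g(x')\|\leq C\,d(x,x')^{1-1/(8n)}\qquad(x,x'\in B).
\]
We may assume that $r$ is small. Then with probability at least $0.9$ we also have $|g_0|\geq1/20$ and $\|g\|\leq C$ on $B(x_0,2r)$. Put $w_i=g_i/g_0-(g_i/g_0)(x_0)$.

Take a maximal $\epsilon$-separated subset of the shell $r/2\leq d(x_0,\cdot)\leq r$, and put $\eta=\epsilon^{1-1/(4n)}$. Given $g_0$ as above, the $w_i$ at a point of the shell are independent Gaussians of standard deviation at least $r/C$. So the expected number of points of the subset with $\|w\|\leq\eta$ is $O(\epsilon^{-1/2})$. With probability at least $0.99$, the radii of the spheres about $x_0$ that come within $\epsilon$ of these points fill a set of measure $O(\epsilon^{1/2})$.

Fix $\epsilon$ small enough in terms of $n$ and $r$. Then $\|w\|>\eta/2$ on a sphere of some radius $r_1\in[r/2,r]$. Let $B^n$ have radius $\eta/2$, and put $W=B(x_0,r_1)\cap w^{-1}(B^n)$. The map $w:W\to B^n$ is proper. It is finite because $W$ lies in an affine space. By Markov's inequality we can choose $g$ so that, in addition, $\Phi_n(g)\leq C$ and $\int_B[g]^*\omega_{FS}^n\leq C$. The latter bounds the degree of $w$.

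\emph{Rotations.} We need the following fact. Let $\Delta$ be an analytic hypersurface of bounded volume in a ball $B^j$ of given radius. Then for at least half of the rotations $k\in U(j)$, there are $R_j$ and $B^{j-1}$, with radii bounded below, such that $B^{j-1}\times\{|t|\leq 2R_j\}$ lies in $B^j$ and $k\Delta$ avoids
\[
B^{j-1}\times\{R_j/10\leq|t|\leq2R_j\}.
\]
Indeed, by Bishop's theorem \cite{Ch} a sequence of counterexamples has a subsequence converging to a hypersurface $\Delta_\infty$, possibly empty. For almost every $k$, the last coordinate axis meets $k\Delta_\infty$ in a discrete set. Suitable radii then exist for $k\Delta_\infty$, and they serve for all late terms. Fatou's lemma gives a contradiction. Note that the part of $k\Delta$ with $|t|\leq 2R_j$ is then finite over $B^{j-1}$, and that its volume bounds its degree.

We now descend on $j$. Suppose that $B^j$ and the $R_i$ with $i>j$ are chosen, that (3) holds for the indices $i>j$, and that $\Phi_j(g)$ is bounded. At a point of $Y_b$ where $dw_1\wedge\dots\wedge dw_j=0$, we have $|w_i|<R_i/10$ for all $i>j$, by (3). This determinantal locus is therefore finite over $B^j$, and its image $\Sigma_j$ is an analytic hypersurface. For $j<n$, the discriminant of the critical values of $w_{j+1}|_{Y_b}$, counted with multiplicity, is bounded and holomorphic off $\Sigma_j$, so it extends to $B^j$. The set $\Delta_j$ is the union of $\Sigma_j$ and its zero set.

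Furthermore, $\Delta_j$ is covered by the image of the locus (a) for $j$ and the projected images of the loci (b), (c) for $j+1$. Their volumes are invariant under $U(j)$. So $\Delta_j$ is a hypersurface of volume at most $C\Phi_j(g)$. Choose $k\in U(j)$ as in the fact above and with $\Phi_{j-1}(kg)\leq4\Phi_j(g)$. Replacing $g$ by $kg$ preserves $W$ and the properties already obtained, and gives (3) for $j$.

All the $R_j$ are bounded below, so the H\"older estimate provides $r'$.
\end{proof}

Over $B^j\setminus\Sigma_j$, the $Y_b$ form a locally trivial family of compact manifolds with corners. To see this, consider a face $\{|w_i|=R_i,\ i\in I\}$ and a linear relation among $dw_1,\dots,dw_j$ and the $dw_i$, $i\in I$, at one of its points. If the largest index occurring is some $i\in I$, the point maps to $\Sigma_i$, contrary to (3). Otherwise it maps to $\Sigma_j$. So Ehresmann's theorem applies.

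\subsection{Chains of polynomial size}
Embed $X$ in $\PP^{2n+1}$ by sections of $H$, and embed $\PP^{2n+1}$ in a Euclidean space by orthogonal projectors. A semialgebraic set has \emph{complexity} at most $D$ if it is defined by at most $D$ real polynomials of degree at most $D$. There is no restriction on their coefficients. The variety $X$ and the graph of $w$ have degree $O(v)$, so they have complexity $v^{O(1)}$.

In bounded ambient dimension, images, closures, connected components, triangulations and Hardt trivializations of data of complexity $D$ have complexity $D^{O(1)}$; see \cite{BPR}. In particular the $Y_b$ have complexity $v^{O(1)}$.

We compute homology with semialgebraic chains \cite{HLTV}, that is, integer combinations of oriented semialgebraic cells modulo subdivision. A chain has \emph{size} at most $D$ if it is a sum of at most $D$ cells of complexity at most $D$, repetitions being allowed. We call a number, set, map or chain \emph{small} if its absolute value, complexity or size is $v^{O(1)}$. When an input of size $D\geq v$ is under discussion, small means $D^{O(1)}$. All exponents are bounded. Smallness of chains is preserved by boundaries, restriction to small sets, small maps and homotopies, and sums with a small number of terms.

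\begin{definition}
A small compact set $S$, or a pair of such sets, is \emph{tame} if the following hold.
\begin{enumerate}
\item Its homology has a presentation with boundedly many generators, represented by small cycles, and boundedly many relations with small coefficients.
\item For every $D\geq v$, the class of a cycle of size $D$ is a combination of the generators with coefficients $D^{O(1)}$. If the class is zero, the cycle bounds a chain of size $D^{O(1)}$.
\end{enumerate}
\end{definition}

A class is small if it has small coefficients, and a homomorphism is small if it sends the generators to small classes. Inclusions of tame sets induce small homomorphisms.

A solvable integer linear system of bounded size with small coefficients has a small solution, and its homogeneous solutions have a small basis. Hence kernels and cokernels of small homomorphisms have small presentations, and small elements of the image have small preimages. In particular, inverses of small isomorphisms are small. We use these remarks freely.

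\begin{lemma}\label{gluing}
If $S'\subset S$ are tame, so is $(S,S')$. If $S_1$, $S_2$ and $S_1\cap S_2$ are tame, so is $S_1\cup S_2$.
\end{lemma}

\begin{proof}
In both cases there is an exact sequence of chain complexes $0\to\mathcal C'\to\mathcal C\to\mathcal C''\to0$, in which the first two terms are tame and small chains have small lifts. Represent generators of $N=\ker(H_*\mathcal C'\to H_*\mathcal C)$ by small cycles, and fill these by small chains in $\mathcal C$. The fillings map to small cycles $e_i$ in $\mathcal C''$.

Take a small cycle in $\mathcal C''$. After subtracting a small combination of the $e_i$, the boundary of a small lift is null-homologous in $\mathcal C'$, so it has a small filling there. Thus the difference is the image of a small cycle of $\mathcal C$. This shows that the $e_i$ and the generators of $H_*\mathcal C$ generate with small coefficients.

If the cycle is null-homologous, no $e_i$ is needed, and the resulting class in $H_*\mathcal C$ has a small preimage in $H_*\mathcal C'$. Subtracting a representative and filling in $\mathcal C$ proves (2). Finally, a full set of relations consists of those of the cokernel of $H_*\mathcal C'\to H_*\mathcal C$ and one lift of each relation of $N$. These lifts are small by the previous paragraph.
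\end{proof}

\begin{lemma}\label{interval}
Let $f:S\to\RR$ be a small continuous function on a small compact set, with tame fibers $S_t$. Suppose there are boundedly many special values such that, whenever $[t,t']$ contains none of them, both $S_t$ and $S_{t'}$ include into $S_{[t,t']}=f^{-1}[t,t']$ by homology isomorphisms, and the resulting map $H_*S_{t'}\to H_*S_t$ is small. Then $S$ is tame.
\end{lemma}

\begin{proof}
By Hardt's theorem, $f$ has small trivializations outside a small number of values, among which we include the special ones. Subdivide at these values and at the midpoints between them.

Each resulting slab has a small deformation retraction onto one of its end fibers. Indeed, triangulate the slab with the fiber over its Hardt value as a full subcomplex. Use the trivialization to push the slab into the open star of that fiber, and then retract linearly along the simplices. So the slabs are tame. By Lemma \ref{gluing}, it suffices to treat a union of consecutive slabs, with ends $t_0<\dots<t_k$, that contains no special value.

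Let $c$ be a small cycle in this union. For $0<i<k$, the boundary of $c|_{f>t_i}$ is a small null-homologous cycle in $S_{t_i}$. Subtracting a small filling gives a small cycle $c_i$ in $S_{[t_i,t_k]}$. Put $c_0=c$ and $c_k=0$. Then $c_i-c_{i+1}$ is a small cycle in a single slab. By the hypothesis on transport, the class of $c_i=\sum_{l\geq i}(c_l-c_{l+1})$ is represented by a small cycle $z_i$ in $S_{t_i}$, with $z_k=0$. Each $c_i-c_{i+1}-z_i+z_{i+1}$ has a small filling in its slab. Summing, we find that $c-z_0$ bounds a small chain. So the union inherits tameness from $S_{t_0}$.
\end{proof}

\subsection{Transport of thimbles}\label{transport}
Our aim is to prove that $Y$ is tame. The following Lemma limits the ways in which critical values can move around each other.

\begin{lemma}\label{annuli}
Given $\epsilon>0$ and $s$, there is $Q$ with the following property. Let $h$ be a holomorphic map to $\PP^1\setminus\{0,1,\infty\}$, defined on the connected $s!$-fold cover of $\{a/Q<|t|<Qa'\}$, or on the disc $\{|t|<Qa'\}$. Then the part over $\{a\leq|t|\leq a'\}$, respectively $\{|t|\leq a'\}$, has image of spherical diameter at most $\epsilon$.

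Moreover, let $T$ be a set of at most $s$ points. Then $\{|t|\leq1\}\setminus T$ is covered by discs, annuli and punctured discs, in number bounded in terms of $s$ and $Q$, whose enlargements by the factor $Q$ lie in $\{|t|<2\}\setminus T$.
\end{lemma}

\begin{proof}
For discs, this is the Schwarz lemma. For annuli, the Schwarz lemma shows that the images of the two boundary circles have spherical length $O(s!/\log Q)$. One of $0,1,\infty$ is far from both images, and we may assume that it is $\infty$. Then $h$ has the same mean value on the two circles, and the maximum principle gives the assertion.

For each $c\in T$, consider the radii $\varrho<1/(4Q)$ such that $\{\varrho/Q<|t-c|<Q\varrho\}$ avoids $T$. They form at most $s$ intervals, and we take the corresponding annuli that meet the unit disc. For a point not yet covered, the distance to a nearest $c\in T$ is either at least $1/(4Q)$ or within a factor $Q$ of some $|c-c'|$ with $c'\in T$. Boundedly many discs cover all such points.
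\end{proof}

A \emph{good disc of level $j$} is an affine map $\beta:\{|t|<2\}\to B^j$ such that $\beta^{-1}(\Delta_j)$ has at most $s$ points. Away from these points, the groups $H_*(Y_{\beta(t)})$ form a local system.

\begin{proposition}\label{tame}
For $0\leq j\leq n$:
\begin{itemize}
\item[$(A_j)$] The set $Y_b$ is tame for every $b\in B^j$.
\end{itemize}
For $1\leq j\leq n$ there is a bounded $Q_j\geq2$ such that, for every good disc $\beta$ of level $j$:
\begin{itemize}
\item[$(B_j)$] Transport along any segment in $\{|t|\leq1\}\setminus\beta^{-1}(\Delta_j)$ is small.
\item[$(C_j)$] If $\{\varrho/Q_j<|t-c|<Q_j\varrho\}$ lies in $\{|t|<2\}\setminus\beta^{-1}(\Delta_j)$, the eigenvalues of the monodromy along $|t-c|=\varrho$ have absolute value one.
\end{itemize}
\end{proposition}

\begin{proof}
For $j=n$, the $Y_b$ are finite sets of bounded cardinality, and the assertions are clear. Let $j<n$ and assume them for $j+1$. Put $y=w_{j+1}/R_{j+1}$. For a subset $I$ of the closed unit disc, let $Y_{b,I}$ be its preimage in $Y_b$. By Proposition \ref{polydisc}(3), $t\mapsto(b,R_{j+1}t)$ is a good disc of level $j+1$.

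\emph{Step 1: proof of $(A_j)$.} For every segment $I$, Lemma \ref{interval}, together with $(A_{j+1})$ and $(B_{j+1})$, shows that $Y_{b,I}$ is tame. Apply Lemma \ref{interval} once more, to $\operatorname{Re}y$ on $Y_b$. The special values are $\pm1$ and the real parts of the points coming from $\Delta_{j+1}$. Between special values, a vertical chord $I$ and a point $p\in I$ give a small isomorphism $H_*Y_{b,p}\to H_*Y_{b,I}$. So transport between chords is small by $(B_{j+1})$. This proves $(A_j)$. From now on $j\geq1$.

\emph{Step 2: small thimbles.} Let $b\notin\Delta_j$. The function $y$ on $Y_b$ has at most $s$ critical points. They are interior and nondegenerate, with distinct values $y_i$, and $|y_i|<1/10$. For a regular value $p$, the space $Y_b$ is obtained up to homotopy from $Y_{b,p}$ by attaching one $(n-j)$-cell for each $y_i$. So $\MM_{b,p}=H_*(Y_b,Y_{b,p})$ is free and concentrated in degree $n-j$. Each path from some $y_i$ to $p$ through regular values defines a thimble in it, up to sign. The pair is tame by Lemma \ref{gluing}.

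For a segment $I$ from $y_i$ to $p$, the thimble is the image of a generator of $H_*(Y_{b,I},Y_{b,p})\cong\ZZ$, and so it is small. For a segment $I$ of regular values, transport of $\MM_{b,p}$ in the variable $p$ is small, since it factors through the tame pair $(Y_b,Y_{b,I})$.

Now take a circle in the unit $y$-disc as in $(C_{j+1})$, and let $T$ be the monodromy of $\MM_{b,p}$ along it. It is small, because the circle is homotopic to an inscribed square. By the exact sequence of the pair and $(C_{j+1})$, its eigenvalues have absolute value one. Its rank is bounded, so unitary triangularization gives $\|T^e\|\leq(v|e|)^{O(1)}$ for $e\neq0$.

We conclude that a thimble has size $D^{O(1)}$ if its path is homotopic to a concatenation of boundedly many segments and boundedly many such circles, each traversed at most $D$ times, where $D\geq v$.

\emph{Step 3: moving the base point.} Let $b(t)$, $0\leq t\leq1$, be a path in $B^j\setminus\Delta_j$. For each $i$, consider the functions
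\begin{equation}\label{differences}
y_k(t)-y_i(t)\quad(k\neq i)\qquad\text{and the constant }1/2 .
\end{equation}
Suppose that every ratio of two of them stays in a set of spherical diameter $\epsilon$, and that their arguments change by at most $D\geq v$. We claim that, if $\epsilon$ is small enough in terms of $n$ and $r$, the transport $\MM_{b(0),p}\to\MM_{b(1),p}$ has entries $D^{O(1)}$. Here $p$ is a point with $|p|=1/2$ that depends only on $b(0)$.

Choose $p$ to make an angle of at least $\pi/s^2$ with all the differences $y_k(0)-y_i(0)$. The polygonal paths from $y_i$ to $y_i+p$ to $p$ give a basis of $\MM_{b(0),p}$ consisting of small thimbles. It suffices to follow one of these paths.

Fix $i$, and order the functions \eqref{differences} by their absolute values at $t=0$. Cut the list into groups wherever the ratio of consecutive values exceeds $Q'=4Q_{j+1}^{2s+2}$. Choose a leader in each group, taking $1/2$ in the last. If $\epsilon$ is small enough, then for all $t$:
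\begin{itemize}
\item consecutive groups are separated by an annulus about $y_i(t)$ whose radii have ratio at least $Q'/2$;
\item the argument of a member of a group, relative to its leader, has changed by less than $1/s^2$.
\end{itemize}
At time $t$, let the path cross each group radially, in the direction of $p$ rotated by the change in the argument of the leader. Join these radial pieces by circular arcs in the separating annuli, and finish with the segment from $y_i(t)+p$ to $p$. This is a continuous family of paths avoiding the other critical values, so its thimbles are parallel.

At $t=1$ the arcs wind at most $D$ times. Each separating annulus contains $s+1$ disjoint annuli of ratio $Q_{j+1}^2$, and one of them avoids $\Delta_{j+1}$. Move the arc onto its middle circle. The claim now follows from Step 2.

\emph{Step 4: proof of $(B_j)$ and $(C_j)$.} Let $\beta$ be a good disc of level $j$, and let $|p|=1/2$. Then $t\mapsto(\beta(t),R_{j+1}p)$ is a good disc of level $j+1$ that avoids $\Delta_{j+1}$. By the cell attachments of Step 2, applied at all higher levels, $Y_{b,p}$ has no homology in degrees $\geq n-j$. Thus $H_{n-j}(Y_b)$ is a subgroup of $\MM_{b,p}$, and each other $H_i(Y_b)$ is a quotient of $H_i(Y_{b,p})$. By $(B_{j+1})$ and $(C_{j+1})$, we only have to control $\MM_{b,p}$.

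Off $\beta^{-1}(\Delta_j)$, the ratios of distinct functions \eqref{differences} are holomorphic, up to permutation of the $y_i$, and omit $0,1,\infty$. Take $Q$ from Lemma \ref{annuli} for the $\epsilon$ of Step 3. A segment meets each disc or annulus of that Lemma in at most two intervals. So it splits into boundedly many pieces on which all ratios have diameter at most $\epsilon$. On each piece, $y_k-y_i$ is a nowhere vanishing continuous semialgebraic function of small complexity. Its real part has a small number of sign changes, so its argument changes by a small amount. By Step 3, transport of $H_*(Y_b)$ along each piece is small. This proves $(B_j)$.

Finally put $Q_j=\max(Q,Q_{j+1})$. Step 3 applies to the circle in $(C_j)$ traversed $e$ times, with $D$ growing linearly in $|e|$. So the positive and negative powers of the monodromy on $\MM_{b,p}$ grow polynomially, and $(C_j)$ follows.
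\end{proof}

\subsection{End of the proof}
By Proposition \ref{polydisc} and $(A_0)$, there are radii $r_{-1}<r_0<\dots<r_{2n}=\pi/100$, depending only on $n$ and with $10r_{k-1}\leq r_k$, and tame sets $Y_k(x)$ with
\[
B(x,10r_{k-1})\subset Y_k(x)\subset B(x,r_k)\qquad(x\in X,\ 0\leq k\leq2n).
\]
All implied constants now depend only on $n$. Let $\mathcal X\subset X$ be a maximal $r_{-1}$-separated set. By \eqref{packing}, it has at most $Cv$ points.

We construct a free complex $\FF$ and a chain map $\alpha$ from $\FF$ to the chains of $X$, one degree at a time, starting from $\FF_{-1}=0$. Each basis element of $\FF_k$ will belong to a point $x\in\mathcal X$, with boundedly many for each $x$. Its boundary will have small coefficients, and $\alpha$ will send it to a small chain in $Y_k(x)$.

Let $\FF_{k-1}(x)$ be spanned by the basis elements of degree $k-1$ belonging to points within $5r_{k-1}$ of $x$. It has bounded rank by \eqref{packing}, and $\alpha$ maps it to chains in $Y_k(x)$. Let $N_k(x)$ be the group of cycles in $\FF_{k-1}(x)$ whose images bound in $Y_k(x)$. By tameness it has a small basis. We attach to $x$ two kinds of basis elements of degree $k$.
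\begin{itemize}
\item For each basis vector $z$ of $N_k(x)$, one element with boundary $z$, mapped to a small filling of $\alpha(z)$ in $Y_k(x)$.
\item For each generator of $H_k(Y_k(x))$, one element with boundary zero, mapped to a small cycle representing it.
\end{itemize}
The resulting complex, in degrees $0,\dots,2n$, has rank at most $Cv$ and entries at most $v^C$.

Triangulate $X$ semialgebraically with simplices of diameter less than $r_{-1}$. For each simplex $\sigma$, choose $x_\sigma\in\mathcal X$ with $\sigma\subset B(x_\sigma,2r_{-1})$. By induction on $k=\dim\sigma$, we define a combination $\gamma(\sigma)$ of the basis elements of $\FF_k$ belonging to $x_\sigma$, and a chain $h(\sigma)$ in $Y_k(x_\sigma)$, such that
\[
\partial\gamma=\gamma\partial,\qquad \partial h+h\partial=\mathrm{id}-\alpha\gamma .
\]
The element $\gamma(\partial\sigma)$ is a cycle in $\FF_{k-1}(x_\sigma)$. Its image bounds the chain $\sigma-h(\partial\sigma)$, which lies in $Y_k(x_\sigma)$. So $\gamma(\partial\sigma)\in N_k(x_\sigma)$, and $\gamma(\partial\sigma)=\partial f$ for a combination $f$ of elements of the first kind. The cycle $\sigma-h(\partial\sigma)-\alpha(f)$ becomes a boundary $\partial h(\sigma)$ in $Y_k(x_\sigma)$ after we add suitable elements of the second kind to $f$. We take the resulting $f$ for $\gamma(\sigma)$. It follows that $H_*(X,\ZZ)$ is a direct summand of $H_*(\FF)$.

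The torsion of $H_k(\FF)$ embeds in that of the cokernel of $\FF_{k+1}\to\FF_k$. The order of the latter divides every nonzero minor of maximal size. By Hadamard's inequality it is at most $(Cv\cdot v^C)^{Cv}$. The universal coefficient theorem completes the proof of Theorem \ref{mthm}. \qed

\section{The bound for canonically polarized and for embedded manifolds}\label{applications}

We first specialize Theorem \ref{mthm} to manifolds with ample canonical divisor, and compare it with examples.

\begin{corollary}
If $K_X$ is ample and $K_X^n<v$, then
\[
\log\#H^*(X,\ZZ)_{\tors}\leq C_n\,v\log v .
\]
Conversely, for each $n\geq2$ there are $c_n>0$ and canonically polarized $n$-folds of arbitrarily large volume with
\[
\log\#H^i(X,\ZZ)_{\tors}\geq c_nK_X^n\qquad\text{for all }2\leq i\leq2n-1 .
\]
\end{corollary}

\begin{proof}
The divisor $mK_X$ is very ample for an $m$ depending only on $n$; see \cite[Corollary 4.2]{He} for an explicit value. Apply Theorem \ref{mthm} to $H=mK_X$.

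For the examples, let $C_1$ be a hyperelliptic curve of genus $\gamma\geq2$, and let $C_2$ be a curve of genus $3$ with a free involution. Let $S$ be the quotient of $C_1\times C_2$ by the product of the two involutions. Then $K_S$ is ample, $K_S^2=8(\gamma-1)$ and $b_1(S)=4$. The group $\pi_1(S)$ surjects onto the orbifold fundamental group of $\PP^1$ with $2\gamma+2$ points of order two, and hence onto $(\ZZ/2)^{2\gamma+1}$. So the torsion subgroups of $H^2(S,\ZZ)$ and $H^3(S,\ZZ)$ have order at least $2^{2\gamma-3}$. Take the product of $S$ with $n-2$ curves of genus two, and use the K\"unneth formula.
\end{proof}

Finally, we return to the setting of Theorem \ref{kv}.

\begin{corollary}
Let $X\subsetneq\PP^N$ be a connected smooth variety of dimension $n$ and degree $D$. Then
\[
\log\#H^*(X,\ZZ)_{\tors}\leq C_n\,D^{n+1}\log(2D).
\]
If $X$ is cut out as a scheme by equations of degree at most $\delta$, then
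\[
\log\#H^*(X,\ZZ)_{\tors}\leq C_N\,\delta^{N}\log(2\delta).
\]
\end{corollary}

\begin{proof}
Let $H_0$ be the hyperplane class. Then $H=K_X+(n+2)H_0$ is very ample \cite[Section 1.8]{La}, and $H-K_X$ is nef. The double point divisors of projections show that $(D-n-2)H_0-K_X$ is nef \cite{BM}. Hence $H^n\leq D^{n+1}$.

In the second situation, the conormal bundle twisted by $\delta H_0$ is globally generated. Taking determinants, we see that $(N-n)\delta H_0-H$ is nef. Since $D\leq\delta^{N-n}$, we get $H^n\leq N^n\delta^N$. Both estimates now follow from Theorem \ref{mthm}.
\end{proof}

\end{document}
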